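# Smooth functionals of covariance operators: sharp dependence on smoothness and efficiency up to effective rank o(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koltchinskii showed that a $C^s$ functional of a Gaussian covariance operator of effective rank $r$ can be estimated at the rate $n^{-1/2}+(r/n)^{s/2}$, with constants depending on $s$. We show that the minimax risk is of order $n^{-1/2}+(\Theta(1)\,s^{-1}\sqrt{r/n})^s$, uniformly in $s$. Analytic functionals, including spectral projections for multiple eigenvalues, can be estimated efficiently whenever $r=o(n)$. This holds under four moments, and the condition $r=o(n)$ cannot be weakened. For Gevrey functionals of order $\beta>1$, the threshold for root-$n$ estimation is $r\asymp n/(\log n)^{2\beta-2}$. We also prove Koltchinskii's conjecture that the iterated bootstrap attains the effective-rank rates.

## 1. Introduction

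Let $X,X_1,\dots,X_n$ be i.i.d. centered vectors in a separable Banach space $E$, with covariance $\Sigma=\mathbb E\,X\otimes X\ne0$. Assume that a Gaussian vector $g\sim N(0,\Sigma)$ exists in $E$. Put
$$
\mathbf r(\Sigma)=\frac{\mathbb E\|g\|^2}{\|\Sigma\|},\qquad \hat\Sigma_n=\frac1n\sum_{i=1}^nX_i\otimes X_i,\qquad \varepsilon(t)=\sqrt{\frac tn}+\frac tn .
$$
Let $F$ be the closed span of the operators $x\otimes x:E^*\to E$ in the operator norm. We estimate $f(\Sigma)$ for a given Borel function $f:F\to\mathbb R$.

Fréchet derivatives carry the usual norm of multilinear forms. For $s=k+\rho$, with $k$ an integer and $\rho\in(0,1]$, set
$$\|f\|_{C^s}=\max_{0\le j\le k}\|f^{(j)}\|_\infty\vee\|f^{(k)}\|_{\mathrm{Lip}_\rho}.$$
For an estimator $T$ write
$$
R(T)=T-f(\Sigma)-f'(\Sigma)[\hat\Sigma_n-\Sigma].
$$
We call $T$ *efficient* if $\sqrt n\,R(T)\to0$ in probability. In the Gaussian model this is asymptotic linearity with the efficient influence function.

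### Best previous results

* Koltchinskii [1, Theorems 2.3–2.7] proved for Gaussian data that jackknife estimators attain the minimax rate $n^{-1/2}+(\mathbf r(\Sigma)/n)^{s/2}$. Koltchinskii and Li [2] treated sub-Gaussian data. The dependence of the constants on $s$ is unspecified. Efficiency is obtained for $\mathbf r(\Sigma)\le n^\alpha$ with fixed $\alpha<1-1/s$.
* Chang and Kuchibhotla [3] treated Gevrey functionals of a mean, whose $j$-th derivatives grow like $C^j(j!)^\beta$. The case $\beta=1$ is the analytic one. They proved efficiency for effective dimension $o(n/\log^{2\beta}n)$. For precision matrix functionals in $\mathbb R^d$ under four moments, their condition is $d\log^2(en)=o(n)$.
* Koltchinskii, Löffler and Nickl [4] reached $\mathbf r(\Sigma)=o(n)$ for linear forms of an eigenvector with a simple eigenvalue, for Gaussian data. The extension to multiple eigenvalues is left open in [1, §1.3 and the end of §2].
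* The iterated bootstrap attains the minimax rate for well-conditioned covariance matrices [5, 6]. The effective-rank version is conjectured in [1, §1.3] and recorded as open in [2]. Bias bounds for particular functionals arising in sketched ridge regression appear in [7].

### What is new

Theorem 1 strengthens the main upper bound of [1] to one whose constants do not depend on the smoothness. Theorem 2 gives matching lower bounds for Hölder and Gevrey classes.

Corollary 3 proves efficiency for Gevrey functionals of a covariance with $\log^{2\beta-2}n$ in place of $\log^{2\beta}n$. This power is optimal, and for analytic functionals no logarithm remains. The corollary also settles the question on spectral projections. Theorem 5 proves the bootstrap conjecture.

## 2. Results

We use one of two assumptions.

**(SG)** $\|\langle X,y\rangle\|_{\psi_2}\le\kappa\|\langle X,y\rangle\|_{L_2}$ for all $y\in E^*$.

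**(M4)** $E$ is Euclidean $\mathbb R^d$, with $d$ arbitrary, and $\|\langle X,y\rangle\|_{L_4}\le\kappa\|\langle X,y\rangle\|_{L_2}$ for all $y$.

Unless stated otherwise, $c$ and $C$ depend only on $\kappa$. For a random vector, $\|Z\|_{L_q}=(\mathbb E\|Z\|^q)^{1/q}$. For convenience, $n=2N$ is even.

We quote two results. Under (SG), [8, Theorem 9] gives, for every sample size and every $t\ge1$,
$$
\|\hat\Sigma_n-\Sigma\|\le C\|\Sigma\|\,\varepsilon(\mathbf r(\Sigma)+t)\quad\text{with probability at least }1-e^{-t}. \tag{1}
$$
By integration, the same bound holds for the $L_t$ norm.

Under (M4), the main theorem of [9] (see also [10]) gives an estimator $\tilde\Sigma$ based on $N$ observations such that, if $n\ge C(\mathbf r(\Sigma)+\log n)$,
$$
\|\tilde\Sigma-\Sigma\|\le C\|\Sigma\|\,\varepsilon(\mathbf r(\Sigma)+\log n)\quad\text{with probability at least }1-n^{-2}. \tag{2}
$$

### The estimator

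Let $1\le k\le N$, and let $f$ be $C^k$ on an open set $\mathcal O$. Let $L\in[0,\infty]$ be the global Lipschitz constant of $f$.

Compute a pilot $\tilde\Sigma$ from the second half of the sample. Use the sample covariance under (SG), and the estimator in (2) under (M4). On the first half put $Y_i=X_i\otimes X_i$, with average $\bar Y$, and define
$$
U_j=\frac1{j!}\binom Nj^{-1}\sum_{i_1<\dots<i_j\le N}f^{(j)}(\tilde\Sigma)[Y_{i_1}-\tilde\Sigma,\dots,Y_{i_j}-\tilde\Sigma],
$$
$$
T'=f(\tilde\Sigma)+U_1+\operatorname{clip}_\tau(U_2+\dots+U_k),\qquad \tau=4L\|\bar Y-\tilde\Sigma\|.
$$
Here $\operatorname{clip}_\tau$ is projection onto $[-\tau,\tau]$, and there is no clipping if $L=\infty$. If $\tilde\Sigma\notin\mathcal O$, set $T'=f(\tilde\Sigma)$. Exchange the two halves to obtain $T''$, and let $T_k=(T'+T'')/2$.

Apart from the clipping, this is the cross-fitted estimator of [3], which builds on [11]. It requires no knowledge of $\|\Sigma\|$ or $\mathbf r(\Sigma)$.

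For $q=j+\rho$, with $j\ge0$ an integer and $\rho\in(0,1]$, define on a ball
$$[f]_q=\|f^{(j)}\|_{\mathrm{Lip}_\rho}/j!.$$
For an integer $q\le k$, this equals $\sup\|f^{(q)}\|/(q-1)!$.

**Theorem 1.** There are constants $C_0,C$, depending only on $\kappa$, with the following property. Let $s=k+\rho$, $r\ge\mathbf r(\Sigma)\vee k$ and $\delta=C_0\|\Sigma\|\varepsilon(r)$. Suppose $B(\Sigma,\delta)\subset\mathcal O$. Take the seminorms on this ball, and put
$$\Lambda=\sum_{j=2}^k[f]_j\,\delta^{j-1}.$$

(a) Under (SG), for $1\le t\le r$, with probability at least $1-16e^{-t}$,
$$|R(T_k)|\le C\big(\|\Sigma\|\Lambda\,\varepsilon(t)+[f]_s\delta^s\big).$$

(b) Under (SG), for every $p\ge1$,
$$\|T_k-f(\Sigma)\|_{L_p}\le C\big(\|\Sigma\|L\,\varepsilon(p)+\|\Sigma\|\Lambda\,\varepsilon(p\wedge r)+[f]_s\delta^s\big).$$

(c) Under (M4), if $\log n\le r\le n/C$, there is an event $\Omega_0$ of probability at least $1-2n^{-2}$ such that
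$$\|R(T_k)\mathbf 1_{\Omega_0}\|_{L_2}\le C\big(\|\Sigma\|\Lambda\,n^{-1/2}+[f]_s\delta^s\big).$$

For global seminorms, the Landau–Kolmogorov inequality gives $\Lambda\le C_s(L+[f]_s\delta^{s-1})$. So for fixed $s$, part (b) recovers the bound of [1, Theorem 2.3] for every $p$.

To state the minimax result, take Gaussian data in $E=\ell_2$ and define
$$
\mathcal R(\mathcal F)=\sup_{f\in\mathcal F}\ \inf_T\ \sup_{\|\Sigma\|\le1,\ \mathbf r(\Sigma)\le r}\|T-f(\Sigma)\|_{L_2}.
$$
Let $\mathcal H_s=\{f:\|f\|_{C^s}\le1\}$ and $\mathcal G_\beta=\{f:\|f^{(j)}\|_\infty\le(j!)^\beta\text{ for all }j\ge0\}$.

**Theorem 2.** Let $2\le r\le n$.

(a) With absolute constants, for all $s>1$,
$$
c\Big[\frac1{\sqrt n}+\Big(\frac cs\sqrt{\frac rn}\Big)^s\Big]\le\mathcal R(\mathcal H_s)\le C\Big[\frac1{\sqrt n}+\Big(\frac Cs\sqrt{\frac rn}\Big)^s\Big].
$$

(b) For $\beta>1$, with constants depending only on $\beta$,
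$$
c\Big[\frac1{\sqrt n}+e^{-C(n/r)^{1/(2\beta-2)}}\Big]\le\mathcal R(\mathcal G_\beta)\le C\Big[\frac1{\sqrt n}+e^{-c(n/r)^{1/(2\beta-2)}}\Big].
$$

(c) If $r\le cn$, then $\mathcal R(\mathcal G_1)\asymp n^{-1/2}$.

The upper bounds hold under (SG) in every separable Banach space, with constants also depending on $\kappa$.

In particular, for $\beta>1$ and a large enough $C$, we have $\sqrt n\,\mathcal R(\mathcal G_\beta)\to\infty$ when $r\ge Cn/(\log n)^{2\beta-2}$. With a small constant instead, efficient estimation is possible.

**Corollary 3.** Fix $\kappa$, $\beta\ge1$ and $\gamma>0$, and assume (SG) or (M4). Suppose that for some $a\ge\|\Sigma\|/\gamma$,
$$
\|f^{(j)}\|\le(j!)^\beta a^{-j}\quad\text{on }B(\Sigma,a)\subset\mathcal O,\qquad j\ge1. \tag{3}
$$
There is $c=c(\kappa,\beta,\gamma)>0$ such that, if $\mathbf r(\Sigma)\le cn/(\log n)^{2\beta-2}$ and $k_n=\lceil\log n\rceil$, then
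$$
\sqrt n\,R(T_{k_n})=O_P\Big(\sqrt{\frac{\mathbf r(\Sigma)+\log n}{n}}\Big)\qquad(n\to\infty),
$$
uniformly over these models and functionals. For $\beta=1$, the estimator is therefore root-$n$ consistent when $\mathbf r(\Sigma)\le cn$, and efficient when $\mathbf r(\Sigma)=o(n)$.

**Spectral projections.** In a Hilbert space, let $P_l(S)$ be the projection onto the top $l$ eigenvectors of $S$. It is defined on $\mathcal O=\{S:\lambda_l(S)>\lambda_{l+1}(S)\}$. Let $f(S)=\operatorname{tr}(P_l(S)H)$ on $\mathcal O$, and zero elsewhere, where $H$ has nuclear norm at most one.

Write $\lambda_l(\Sigma)-\lambda_{l+1}(\Sigma)=4a$, and let $\mu$ be the midpoint of this gap. For $S\in B(\Sigma,a)$, the spectrum of $S$ is at distance at least $a$ from $\mu$, and
$$
P_l(S)=\frac I2+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}(S-\mu-iy)^{-1}dy .
$$
Differentiating the resolvent gives, for $j\ge1$,
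$$\|P_l^{(j)}(S)\|\le\frac{j!}{2\pi}\int_{\mathbb R}(a^2+y^2)^{-(j+1)/2}dy\le j!\,a^{-j}.$$
Thus (3) holds with $\beta=1$. The projection onto an eigenspace of any finite multiplicity is a difference of two such projections. Its linear functionals can therefore be estimated efficiently when $\mathbf r(\Sigma)=o(n)$ and the adjacent gaps are comparable to $\|\Sigma\|$.

**Precision matrices.** For unit vectors $y,z$ and $a=\lambda_{\min}(\Sigma)/2$, the functional $a\langle S^{-1}y,z\rangle$ satisfies (3) with $\beta=1$. If the spectrum of $\Sigma$ is bounded above and away from zero, then $d=o(n)$ suffices for efficient estimation of $\langle\Sigma^{-1}y,z\rangle$ under (M4).

The condition $\mathbf r(\Sigma)=o(n)$ is optimal. Let $e_0,e_1,\dots$ be the standard basis of $\ell_2$.

**Proposition 4.** Fix $\alpha\in(0,1]$. No sequence of estimators of $\langle P_1(\Sigma)e_0,e_0\rangle$ is efficient uniformly over Gaussian models with $\|\Sigma\|\le1$, $\lambda_1-\lambda_2\ge1/4$ and $\mathbf r(\Sigma)\le\alpha n$.

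Finally, let $\mathcal T_n\varphi(S)$ be the expectation of $\varphi(\hat\Sigma_n)$ under $N(0,S)$, and let $\mathcal B_n=\mathcal T_n-I$. The iterated bootstrap, or bootstrap chain, estimator is $f_m(\hat\Sigma_n)$, where $f_m=\sum_{j=0}^m(-\mathcal B_n)^jf$.

**Theorem 5.** Let $X$ be Gaussian in a separable Banach space, with $\|\Sigma\|\le1$ and $\mathbf r(\Sigma)\le r\le n$. Let $s=k+\rho>2$, $\|f'\|_{C^{s-1}}\le1$ and $2m+2\ge s$. Then for all $p\ge1$,
$$
\|f_m(\hat\Sigma_n)-f(\Sigma)\|_{L_p}\le C_{m,s}\big(\varepsilon(p)+(r/n)^{s/2}\big),
$$
$$
\|R(f_m(\hat\Sigma_n))\|_{L_2}\le C_{m,s}\big(\sqrt r/n+(r/n)^{s/2}\big).
$$

The case $m=k$ is the conjecture in [1]. The theorem shows that about half as many iterations suffice.

## 3. U-statistics of high order

The main step is to bound a multilinear U-statistic of order $j$ while losing only a factor $C^j$. We do this by writing it as an average of polynomial values at randomly weighted sample means. Complex weights of this kind were used by Ortega-Cerdà, Ounaïes and Seip [12] to extract the square-free part of a polynomial.

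Let $w_1,w_2,\dots$ be i.i.d. copies of $w=2e^{i\theta}$, independent of all other variables, where $\theta$ has density $(1+\cos\theta)/(2\pi)$ on $[-\pi,\pi]$. Then
$$|w|=2,\qquad \mathbb Ew=1,\qquad \mathbb Ew^l=0\quad(l\ge2).$$
For $x,y\in F$ put $|x+iy|=\|x\|+\|y\|$. The complex extension of a real $m$-linear form $M$ satisfies $|M[z,\dots,z]|\le\|M\||z|^m$.

**Lemma 6.** If $M$ is a bounded symmetric $m$-linear form, $1\le m\le\nu$, and $z_1,\dots,z_\nu\in F$, then
$$
\Big|\binom\nu m^{-1}\sum_{|I|=m}M[(z_l)_{l\in I}]\Big|\le e^m\|M\|\ \mathbb E_w\Big|\frac1\nu\sum_{l=1}^\nu w_lz_l\Big|^m .
$$

*Proof.* Put $z=\sum_lw_lz_l$ and expand $M[z,\dots,z]$. Every term with a repeated index has mean zero. Hence
$$\mathbb E_wM[z,\dots,z]=m!\sum_{|I|=m}M[(z_l)_{l\in I}].$$
Now use $m!\binom\nu m\ge m!(\nu/m)^m\ge(\nu/e)^m$. ∎

Let $\xi_1,\dots,\xi_N$ be i.i.d. centered vectors in $F$, with average $\bar\xi$. Fix $h\in F$, $b>0$, and bounded symmetric $j$-linear forms $M_j$ for $2\le j\le k\le N$. Put
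$$
V=\sum_{j=2}^k\binom Nj^{-1}\sum_{|I|=j}M_j[(h+\xi_l)_{l\in I}],\qquad D=\sum_{j=2}^kj\|M_j\|(130b)^{j-1}.
$$
Then $\mathbb EV=\sum_jM_j[h,\dots,h]$.

**Proposition 7.**

(i) Suppose $\|u(\xi_1)\|_{\psi_1}\le\sigma\|u\|$ for all $u\in F^*$. Suppose also that $r\ge k$ and $\|h\|\vee\|\bar\xi\|_{L_r}\le b$. Then, with an absolute constant $C$,
$$\mathbb P\big(|V-\mathbb EV|>C\sigma D\,\varepsilon(t)\big)\le3e^{-t},\qquad 1\le t\le r.$$

(ii) Suppose $\dim F<\infty$ and $\|u(\xi_1)\|_{L_2}\le\sigma\|u\|$ for all $u\in F^*$. Let $G$ be centered Gaussian with the covariance of $\xi_1$, and suppose $\|h\|\vee N^{-1/2}\|G\|_{L_{2k}}\le b$. Then
$$\|V-\mathbb EV\|_{L_2}\le\sigma D/\sqrt N.$$

*Proof.* The statistic $V$ is affine in each $\xi_i$. Conditioning on $\xi_1,\dots,\xi_i$ therefore replaces the remaining variables by zero. Since $\binom Nj=\frac Nj\binom{N-1}{j-1}$, the martingale decomposition is
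$$
V-\mathbb EV=\frac1N\sum_{i=1}^ND_i(\xi_i), \tag{4}
$$
where $D_i\in F^*$ depends only on $\xi_1,\dots,\xi_{i-1}$ and is given by
$$
D_i(y)=\sum_{j=2}^kj\binom{N-1}{j-1}^{-1}\sum_{|I|=j-1,\ i\notin I}M_j\big[y,(h+\xi_l\mathbf 1_{l<i})_{l\in I}\big].
$$
Put $Z_i=N^{-1}\sum_{l\le i}w_l\xi_l$. Apply Lemma 6 to $M_j[y,\cdot]$ with $\nu=N-1\ge N/2$, and use $|w_lh|\le4\|h\|$. This gives
$$
\|D_i\|\le\sum_{j=2}^kj\|M_j\|\,e^{j-1}\,\mathbb E_w\big(4\|h\|+2|Z_{i-1}|\big)^{j-1}. \tag{5}
$$

For $a_l\in[0,1]$ and $q\ge1$, we have $\|\sum a_l\xi_l\|_{L_q}\le\|\sum\xi_l\|_{L_q}$. Indeed, the left side is convex in $(a_l)$, and at a vertex of the cube the sum is a conditional expectation of the full sum. Splitting the real and imaginary parts of $w_l/2$ into positive and negative parts, we obtain
$$
\big(\mathbb E\,\mathbb E_w|Z_i|^q\big)^{1/q}\le8\|\bar\xi\|_{L_q}. \tag{6}
$$

(i) By convexity, $Q_i=\mathbb E_w|Z_i|^r$ is a nonnegative submartingale. By (6) and Doob's inequality, $\max_iQ_i\le(8eb)^r$ with probability at least $1-e^{-r}$. Since $j-1\le r$ and $e(4+16e)<130$, inequality (5) gives $\max_i\|D_i\|\le D$ on this event.

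On the same event, (4) equals $N^{-1}\sum_id_i$, where $d_i=D_i(\xi_i)\mathbf 1\{\|D_i\|\le D\}$. The $d_i$ are martingale differences with conditional $\psi_1$ norm at most $\sigma D$. Thus
$$\mathbb E[e^{\lambda d_i}\mid\xi_1,\dots,\xi_{i-1}]\le e^{C\lambda^2\sigma^2D^2}\qquad\text{for }|\lambda|\le(C\sigma D)^{-1}.$$
Chernoff's bound gives $|N^{-1}\sum d_i|\le C\sigma D\varepsilon(t)$ with probability at least $1-2e^{-t}$.

(ii) The polynomial $V^2$ has degree at most two in each $\xi_i$. Hence $\operatorname{Var}V$ depends only on the covariance of $\xi_1$, and we may assume that the $\xi_i$ are Gaussian. Then $\|\bar\xi\|_{L_{2k}}\le b$. By (5), Jensen's inequality, and (6) with $q=2(j-1)$,
$$\|D_i\|_{L_2}\le\sum_jj\|M_j\|(20eb)^{j-1}\le D.$$
The terms of (4) are orthogonal, and $\mathbb ED_i(\xi_i)^2\le\sigma^2\mathbb E\|D_i\|^2$. The claim follows. ∎

## 4. Proofs of the upper bounds

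### Moments of $X\otimes X$

From now on $\xi_i=Y_i-\Sigma$. For $u\in F^*$ and $p\ge2$,
$$
\|u(X\otimes X)\|_{L_p}\le\|u\|\sup_{\|y\|\le1}\|\langle X,y\rangle\|_{L_{2p}}^2. \tag{7}
$$
To see this, take a bounded $\zeta$ with $\|\zeta\|_{L_{p/(p-1)}}\le1$. Then
$$\mathbb E\,\zeta\,u(X\otimes X)\le\|u\|\,\|\mathbb E\,\zeta X\otimes X\|=\|u\|\sup_{\|y\|,\|z\|\le1}\mathbb E\,\zeta\langle X,y\rangle\langle X,z\rangle,$$
and Hölder's inequality applies. So we can take $\sigma=C\|\Sigma\|$ in Proposition 7(i) under (SG), and in Proposition 7(ii) under (M4).

Under (M4), let $G$ be the symmetric Gaussian matrix with the covariance of $\xi_1$. For $y,z$ in the unit ball,
$$
\mathbb E\big(\langle Gy,y\rangle-\langle Gz,z\rangle\big)^2\le\mathbb E\langle X,y-z\rangle^2\langle X,y+z\rangle^2\le4\kappa^4\|\Sigma\|\,\mathbb E\langle g,y-z\rangle^2 .
$$
The Sudakov–Fernique inequality, applied to $G$ and $-G$, gives $\mathbb E\|G\|\le4\kappa^2\|\Sigma\|\sqrt{\mathbf r(\Sigma)}$. Gaussian concentration and (7) then give
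$$
\|G\|_{L_{2k}}\le C\|\Sigma\|\sqrt{\mathbf r(\Sigma)+k}. \tag{8}
$$

### Proof of Theorem 1

Let $h=\Sigma-\tilde\Sigma$, $b=C_1\|\Sigma\|\varepsilon(r)$ and $\delta=130b$. By (1), (2) and (8), we can choose $C_1\ge1$ so that the following hold.

* Under (SG), $\|\bar\xi\|_{L_r}\le b$ and $\mathbb P(\|h\|>b)\le e^{-r}$.
* Under (M4), $N^{-1/2}\|G\|_{L_{2k}}\le b$ and $\mathbb P(\|h\|>b)\le n^{-2}$.

Condition on a pilot with $\|h\|\le b$, and take $M_j=f^{(j)}(\tilde\Sigma)/j!$. Then $V=U_2+\dots+U_k$ and $D\le\Lambda$. If $k=1$, set $V=0$. Put
$$v=f(\Sigma)-f(\tilde\Sigma)-f'(\tilde\Sigma)[h].$$
Taylor's formula gives $|\mathbb EV-v|\le[f]_s\delta^s$. By the definition of $T'$,
$$
R':=T'-f(\Sigma)-f'(\Sigma)[\bar\xi]=\big(f'(\tilde\Sigma)-f'(\Sigma)\big)[\bar\xi]+\operatorname{clip}_\tau(V)-v.
$$

Let $\omega$ be the supremum of $\|f'(S)-f'(\tilde\Sigma)\|$ over the segment from $\tilde\Sigma$ to $\Sigma$. Then $|v|\le\omega\|h\|$. Also $\omega\le[f]_2\delta\le\Lambda$ if $k\ge2$, and $\omega\le[f]_s\delta^{s-1}$ if $k=1$.

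Next we control the clipping. We have
$$|\operatorname{clip}_\tau(V)-v|\le|V-v|+(|v|-\tau)_+.$$
Since $|v|\le2L\|h\|$, the last term vanishes unless $\|h+\bar\xi\|<\|h\|/2$. Choose a unit functional $u_h$ with $u_h(h)=\|h\|$. If $\|h+\bar\xi\|<\|h\|/2$, then $\|h\|\le2|u_h(\bar\xi)|$. In all cases, therefore,
$$
|R'|\le\big|\big(f'(\tilde\Sigma)-f'(\Sigma)\big)[\bar\xi]\big|+2\omega|u_h(\bar\xi)|+|V-\mathbb EV|+[f]_s\delta^s. \tag{9}
$$
Both linear functionals in (9) are fixed by the conditioning.

(a) By Bernstein's inequality, the first two terms of (9) are at most $C\omega\|\Sigma\|\varepsilon(t)$, except with probability $4e^{-t}$. Proposition 7(i) bounds the third term. Since $\|\Sigma\|\varepsilon(t)\le\delta$, the claimed bound holds for $R'$ with unconditional probability at least $1-8e^{-t}$. Finally, $R(T_k)$ is the average of $R'$ and its counterpart for $T''$.

(c) Take conditional $L_2$ norms in (9), using (7) and Proposition 7(ii). This bounds $\|R'\mathbf 1\{\|h\|\le b\}\|_{L_2}$ as claimed. Let $\Omega_0$ be the event that both pilots lie within distance $b$ of $\Sigma$, and apply the triangle inequality.

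(b) Assume $L<\infty$, and let $\phi(t)$ be the claimed bound with $p=t$. For $1\le t\le r$, part (a) and Bernstein's inequality for the linear term give
$$\mathbb P\big(|T_k-f(\Sigma)|>\phi(t)\big)\le18e^{-t}.$$
For $t>r$ the same follows from (1), because clipping guarantees
$$|T'-f(\Sigma)|\le L\|h\|+5L\|h+\bar\xi\|$$
for every pilot. Hence the error is stochastically dominated by $\phi(3+\eta)$, with $\eta$ standard exponential. The function $\phi$ is nondecreasing and $\phi(t)/t$ is nonincreasing. So $\phi(3+\eta)\le\phi(p)(1+(3+\eta)/p)$, which has $L_p$ norm at most $5\phi(p)$. ∎

### Proof of Corollary 3

Under (3), $[f]_j\le j(j!)^{\beta-1}a^{-j}\le(2j^{\beta-1}/a)^j$ on $B(\Sigma,a)$. Suppose that an integer $s\ge2$ satisfies
$$2s^{\beta-1}\delta/a\le1/e. \tag{10}$$
Then $\delta<a$, and for $2\le j\le s$,
$$[f]_j\delta^{j-1}\le4j^{2\beta-2}e^{-(j-2)}\delta/a^2.$$
With $k=s-1$ it follows that
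$$
\Lambda\le C_\beta\,\delta/a^2,\qquad[f]_s\delta^s\le e^{-s}. \tag{11}
$$
Take $s=k_n+1$ and $r=\mathbf r(\Sigma)+k_n$. For small $c$ and large $n$, we have $\delta/a\le2C_0\gamma\sqrt{r/n}$, and (10) holds. Substitute (11) into Theorem 1(a) or (c), and use $e^{-s}\le1/n$. ∎

### The upper bounds in Theorem 2

The risks are at most one, so we may assume that $n$ is large. We use Theorem 1(b) with $p=2$, $L\le1$ and $\delta\le\bar\delta:=2C_0\sqrt{r/n}$.

For $\mathcal H_s$ with $s\le2$, take $k=1$. For the other classes, if $r\le\sqrt n$, the choice $k=\rho=1$ gives risk $C(n^{-1/2}+r/n)\le2Cn^{-1/2}$. So assume $r>\sqrt n$. Every $k\le k_n$ is then admissible.

For $\mathcal H_s$ we have $\Lambda\le e^{\bar\delta}\le C$ and $[f]_s\le1/k!\le(C/s)^s$. This proves (a) for $s\le k_n$. For $s>k_n$, use $\mathcal H_s\subset\mathcal H_{k_n}$ and $(C/k_n)^{k_n}\le n^{-1/2}$.

For $\mathcal G_\beta$, let $s$ be the largest integer in $[2,k_n]$ with $2s^{\beta-1}\bar\delta\le1/e$. If there is none, then $r>cn$. In that case (b) is trivial and (c) does not apply. Otherwise (11) gives risk $C(n^{-1/2}+e^{-s})$. Either $s=k_n$, or $\beta>1$ and $s+1>(2e\bar\delta)^{-1/(\beta-1)}$. This proves the upper bounds in (b) and (c). ∎

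## 5. Proofs of the lower bounds

Let $\Pi$ be the projection onto $\mathbb R^d=\operatorname{span}(e_1,\dots,e_d)$. For $x\in\mathbb R^d$ with $\|x\|\le1/2$, set
$$
\Delta_x=e_0\otimes x+x\otimes e_0,\qquad\Sigma_x=\tfrac12e_0\otimes e_0+\tfrac18\Pi+\tfrac14\Delta_x=\Sigma_0^{1/2}(I+\Delta_x)\Sigma_0^{1/2}.
$$
Then $\|\Sigma_x\|\le1$, $\mathbf r(\Sigma_x)\le d+1$ and $x=4\Pi\Sigma_xe_0$.

Let $\ell_x$ be the likelihood ratio of $n$ observations from $N(0,\Sigma_x)$ against $N(0,\Sigma_0)$. A Gaussian integral gives
$$
\mathbb E_0\,\ell_x\ell_{x'}=\det(I-\Delta_x\Delta_{x'})^{-n/2}=(1-\langle x,x'\rangle)^{-n}\le e^{n\langle x,x'\rangle+n\langle x,x'\rangle^2}. \tag{12}
$$

### The lower bounds in Theorem 2

Take $d=\lfloor r\rfloor-1\ge r/3$.

**The parametric term.** The functional $\frac12\sin\langle Se_0,e_1\rangle$ belongs to all the classes. Its values at $\Sigma_0$ and at $\Sigma_x$, for $x=e_1/(2\sqrt n)$, differ by at least $c/\sqrt n$. By (12), the $\chi^2$ divergence between these two models is less than one. Le Cam's two-point bound gives risk at least $c/\sqrt n$.

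**Signs that cannot be estimated.** Let $\vartheta=\frac12\sqrt{d/n}$. By comparison of volumes, the ball of radius $\vartheta$ in $\mathbb R^d$ contains $\vartheta/8$-separated points $x_1,\dots,x_J$ with $J\ge8^d$. For independent uniform signs $\tau_l$, (12) gives
$$
\mathbb E_\tau\mathbb E_0\Big(\frac1J\sum_l\tau_l\ell_{x_l}\Big)^2\le\frac{e^{d/2}}{8^d}\le\frac14 .
$$
Fix signs for which $\mathbb E_0|J^{-1}\sum_l\tau_l\ell_{x_l}|\le1/2$.

Suppose $f(\Sigma_{x_l})=A\tau_l$ for all $l$, where $A>0$. We may restrict attention to estimators with $|T|\le A$. For these,
$$
\frac1J\sum_l\mathbb E_{x_l}|T-A\tau_l|=A-\mathbb E_0\Big[T\cdot\frac1J\sum_l\tau_l\ell_{x_l}\Big]\ge\frac A2. \tag{13}
$$
It remains to find such an $f$ in each class with $A$ as large as claimed. As in [1, 13], we use disjoint bumps.

**Bumps.** Let $a_1\ge a_2\ge\dots>0$ with $\sum a_i\le1/2$. Convolve $\mathbf 1_{[-1/2,1/2]}$ with the uniform densities on all the intervals $[-a_i,a_i]$. This classical construction [14, §1.3] gives a smooth $\psi$, supported in $[-1,1]$, with
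$$0\le\psi\le\psi(0)=1,\qquad|\psi^{(j)}|\le(a_1\cdots a_j)^{-1}.$$
Put $\Psi(y)=\psi(\|y\|^2)$. For $\|y\|\le1$ and $\|z\|=1$,
$$
\Psi^{(j)}(y)[z,\dots,z]=\sum_{l\le j/2}\frac{j!}{l!(j-2l)!}\,\psi^{(j-l)}(\|y\|^2)\,(2\langle y,z\rangle)^{j-2l}.
$$
Since $\frac{j!}{l!(j-2l)!}\le\binom jlj^l$ and $j\le1/a_j$, the absolute value of this sum is at most $(3/a_j)^j$. By Banach's theorem, the norm of a symmetric form on a Hilbert space equals its supremum on the diagonal. Thus $\|\Psi^{(j)}\|_\infty\le(3/a_j)^j$.

Define
$$
f(S)=A\sum_l\tau_l\,\Psi\Big(\frac{4\Pi Se_0-x_l}{\vartheta/20}\Big).
$$
The summands have disjoint supports. Therefore $f(\Sigma_{x_l})=A\tau_l$, $\|f\|_\infty\le A$, and
$$\|f^{(j)}\|_\infty\le A(\lambda/a_j)^j,\qquad\text{where }1\le\lambda:=240/\vartheta\le C\sqrt{n/r}.$$
For $\beta>1$ and an integer $K\ge1$, we use the sequence
$$
a_i=\frac{c_\beta}K\min\{1,(K/i)^\beta\},\qquad c_\beta=\frac{\beta-1}{2\beta}.
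$$
Its sum is at most $c_\beta(1+\frac1{\beta-1})=\frac12$.

**Hölder classes.** Take $\beta=2$, $K=k+1\le2s$ and $B=4K\lambda$. Then $\|f^{(j)}\|_\infty\le AB^j$ for $j\le k+1$, and
$$\|f^{(k)}\|_{\mathrm{Lip}_\rho}\le(2AB^k)^{1-\rho}(AB^{k+1})^\rho\le2AB^s.$$
So $f\in\mathcal H_s$ for $A=\frac12B^{-s}\ge\frac12(cs^{-1}\sqrt{r/n})^s$.

**Gevrey classes.** Take $K=\lceil(e^\beta\lambda/c_\beta)^{1/(\beta-1)}\rceil$. Then $\lambda/a_j\le((K\vee j)/e)^\beta$. Since $((K\vee j)/e)^j\le e^Kj!$, we have $f\in\mathcal G_\beta$ for $A=e^{-\beta K}$. Moreover $K\le C_\beta(n/r)^{1/(2\beta-2)}$.

Together with (13), these choices complete the proof of Theorem 2. ∎

### Proof of Proposition 4

We use the usual mixture argument for quadratic functionals. Take $d=\lfloor\alpha n\rfloor-1$ and $\vartheta^2=\sqrt d/(4n)$. Let $x,x'$ be independent and uniform on $\{\pm\vartheta/\sqrt d\}^d$. For large $n$, the operator $\Sigma_0$ and all the $\Sigma_x$ belong to the stated class. By (12),
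$$
\mathbb E_0(\mathbb E_x\ell_x)^2\le e^{n\vartheta^4}\,\mathbb Ee^{n\langle x,x'\rangle}\le e^{1/16+1/32}.
$$
So there is no consistent test of $\Sigma_0$ against this mixture.

Let $f(S)=\langle P_1(S)e_0,e_0\rangle$. Diagonalizing $\Sigma_x$ on $\operatorname{span}(e_0,x)$ gives
$$f(\Sigma_0)=1,\qquad f(\Sigma_x)=\tfrac12+\tfrac12(1+16\vartheta^2/9)^{-1/2}.$$
These values differ by at least $c\sqrt{\alpha/n}$.

Since $f\le1$, we have $f'(\Sigma_0)=0$. The derivative bounds of §2 then give $\|f'(\Sigma_x)\|\le C\vartheta\to0$. By (7), the linear term in $R(T)$ is $o_P(n^{-1/2})$ uniformly over these models. A uniformly efficient estimator would thus have error $o_P(n^{-1/2})$ and would yield a consistent test. This is a contradiction. ∎

## 6. Proof of Theorem 5

On polynomials, the bias of the iterated bootstrap is a polynomial in the reciprocal of the sample size. We bound it crudely at sample sizes of order $r$ and then interpolate. This is in the spirit of the polynomial method of [15]. The action of the nonparametric bootstrap on polynomials is studied in [16].

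In this section, constants may depend on $m$ and $s$. Of the assumptions on $\Sigma$ we use only $\|\Sigma\|\le1$ and $\mathbb E\|X\|^2\le r$, where $1\le r\le n$.

**Step 1: the chain.** Let $A_1:\mathbb R^n\to E$ have columns $X_i/\sqrt n$. Let $\Gamma_1,\Gamma_2,\dots$ be independent $n\times n$ matrices with i.i.d. $N(0,1/n)$ entries. Put
$$A_{j+1}=A_j\Gamma_j,\qquad S_j=A_jA_j^*,\qquad S_0=\Sigma.$$
Given $A_j$, the operator $S_{j+1}$ is the sample covariance of $n$ observations from $N(0,S_j)$. Hence
$$
\mathcal T_n^j\varphi(\Sigma)=\mathbb E\varphi(S_j),\qquad\mathcal T_n^j\varphi(\hat\Sigma_n)=\mathbb E_\Gamma\varphi(S_{j+1}). \tag{14}
$$

We may assume $\dim E<\infty$. Indeed, $X$ is a Gaussian series $\sum Z_ix_i$ that converges in every $L_q$. Its partial sums satisfy the same two assumptions. By (14) and the Lipschitz property of $f$ and $f'$, the quantities to be bounded converge along these partial sums.

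**Step 2: moments.** We claim that, for every sample size $n\ge r$,
$$
\|S_j-\Sigma\|_{L_q}\le C_{j,q}\sqrt{r/n}. \tag{15}
$$
By (1) and $\|\Gamma_i\|_{L_q}\le C_q$, we have $\|S_j\|_{L_q}\le C_{j,q}$.

Let $\zeta\sim N(0,I_n)$ be independent of everything else. Put $\omega_j=\mathbb E_\zeta\|A_j\zeta\|^2=\|S_j\|\mathbf r(S_j)$. By rotation invariance, $A_j\zeta$ has the law of $\chi_1\cdots\chi_jX$, with independent factors and $n\chi_i^2\sim\chi^2_n$. Jensen's inequality and the equivalence of Gaussian moments give $\|\omega_j\|_{L_q}\le C_{j,q}r$.

Applying (1) conditionally, we get
$$
\mathbb E\big[\|S_{j+1}-S_j\|^q\mid A_j\big]^{1/q}\le C_q\big(\sqrt{\|S_j\|\omega_j/n}+\omega_j/n\big).
$$
Now (15) follows from the Cauchy–Schwarz and triangle inequalities.

**Step 3: bias.** The bias of $f_m(\hat\Sigma_n)$ is $(-1)^m\mathcal B_n^{m+1}f(\Sigma)$. By (14), for any $\varphi$ of polynomial growth,
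$$
|\mathcal B_n^{m+1}\varphi(\Sigma)|\le2^{m+1}\max_{j\le m+1}\mathbb E|\varphi(S_j)|. \tag{16}
$$
Write $f=f(\Sigma)+P+Q$, where
$$P(S)=\sum_{j=1}^k\frac1{j!}f^{(j)}(\Sigma)[S-\Sigma,\dots,S-\Sigma],\qquad|Q(S)|\le\|S-\Sigma\|^s.$$
By (15) and (16),
$$
|\mathcal B_n^{m+1}Q(\Sigma)|\le C(r/n)^{s/2},\qquad|\mathcal B_\nu^{m+1}P(\Sigma)|\le C\quad\text{for every integer }\nu\ge r. \tag{17}
$$

Let $M$ be a $j$-linear form with $1\le j\le k$. Expand $\mathbb E_SM[\hat\Sigma_\nu,\dots,\hat\Sigma_\nu]$ according to the partition $\pi$ of $\{1,\dots,j\}$ formed by equal indices. The term for $\pi$ has coefficient
$$\nu^{-j}\,\nu(\nu-1)\cdots(\nu-|\pi|+1).$$
By Wick's formula, this coefficient multiplies a polynomial in $S$ of degree at most $j$ that does not depend on $\nu$. Each coefficient is a polynomial in $1/\nu$ of degree at most $j-1$. Only the partition into singletons has a nonzero constant term, and that term contributes $M[S,\dots,S]$.

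Consequently, on the space of polynomials of degree at most $k$,
$$\mathcal B_\nu=\sum_{l=1}^{k-1}\nu^{-l}\mathcal L_l,$$
where the $\mathcal L_l$ are linear maps of that space into itself and do not depend on $\nu$. Therefore
$$\mathcal B_\nu^{m+1}P(\Sigma)=\nu^{-(m+1)}H(1/\nu)$$
for a polynomial $H$ of degree at most $d_0=(m+1)(k-2)$.

Let $\nu_0=\lceil r\rceil\le n$. By (17), $|H(1/(i\nu_0))|\le C\nu_0^{m+1}$ for $i=1,\dots,d_0+1$. Apply Lagrange interpolation to $z\mapsto H(z/\nu_0)$ at the fixed nodes $1/i$. It gives $|H|\le C\nu_0^{m+1}$ on $[0,1/\nu_0]$. Thus
$$|\mathcal B_n^{m+1}P(\Sigma)|\le C(r/n)^{m+1}\le C(r/n)^{s/2}.$$
Together with (17), this bounds the bias by $C(r/n)^{s/2}$.

**Step 4: fluctuations.** Write $A_1=A_0Z/\sqrt n$, where $A_0A_0^*=\Sigma$ and $Z$ is a standard Gaussian matrix. Then $\|A_0\|\le1$. Let $W=\Gamma_1\cdots\Gamma_j$. For a $C^1$ function $\varphi$, the gradient of $Z\mapsto\varphi(S_{j+1})=\varphi(A_1WW^*A_1^*)$ has Euclidean norm at most
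$$
2n^{-1/2}\|W\|^2\|A_1\|\,\|\varphi'(S_{j+1})\|. \tag{18}
$$
By (14), $\varphi_m(\hat\Sigma_n)$ is a linear combination of the variables $\mathbb E_\Gamma\varphi(S_{j+1})$, $0\le j\le m$, with coefficients depending only on $m$. To each of these we apply the Maurey–Pisier inequality, as in [1, §4]:
$$\|\Phi(Z)-\mathbb E\Phi(Z)\|_{L_p}\le C\sqrt p\,\|\nabla\Phi(Z)\|_{L_p}.$$

First take $\varphi=f$. We have $\|f'\|\le1$ and $\mathbb E\|W\|^2\le C$. By (1), $\|A_1\|_{L_p}\le C(1+\sqrt{p/n})$. Hence
$$\|f_m(\hat\Sigma_n)-\mathbb Ef_m(\hat\Sigma_n)\|_{L_p}\le C\varepsilon(p).$$
With Step 3, this proves the first bound.

Next take $\varphi(S)=f(S)-f(\Sigma)-f'(\Sigma)[S-\Sigma]$. The operator $\mathcal B_n$ annihilates affine functions, so $\varphi_m(\hat\Sigma_n)=R(f_m(\hat\Sigma_n))$. Also $\|\varphi'(S)\|\le\|S-\Sigma\|$. By (15), (18) and Hölder's inequality, the standard deviation of $\varphi_m(\hat\Sigma_n)$ is at most $C\sqrt r/n$. Its mean is the bias bounded in Step 3. This proves the second bound. ∎
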